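\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand*\norm[1]{\left\| #1 \right\|}
\newcommand*\Z{\mathbb{Z}}
\newcommand*\Q{\mathbb{Q}}
\newcommand*\R{\mathbb{R}}
\newcommand*\C{\mathbb{C}}
\newcommand*\T{\mathbb{T}}
\newcommand*\cB{\mathcal{B}}
\newcommand*\cD{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\theoremstyle{plain}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylemma}{Lemma}[section]
\newtheorem{mycor}{Corollary}[section]

\title[Density of uniform hyperbolicity for two frequencies]{Density of uniform hyperbolicity for analytic two-frequency quasiperiodic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avila, Jitomirskaya and Sadel proved that a typical analytic complex 1-frequency cocycle with distinct Lyapunov exponents has a dominated splitting. With three or more frequencies this fails for topological reasons. We prove it for {\it two-frequency} $SL(2,\C)$ cocycles: over any Diophantine shift of $\T^2,$ every analytic cocycle with positive Lyapunov exponent is a limit of uniformly hyperbolic ones. The same holds among Schr\"odinger cocycles with complex potentials, and for a residual set of frequencies. As a corollary, for a generic complex analytic two-frequency potential, the spectrum is nowhere dense in the region of positive Lyapunov exponent.
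\end{abstract}

\maketitle

Let $\T^d=\R^d/\Z^d.$ A frequency $\omega\in\T^d$ and a continuous map $A:\T^d\to SL(2,\C)$ define a quasiperiodic cocycle, with iterates and Lyapunov exponent
\[
A_n(x)=A(x+(n-1)\omega)\cdots A(x),\qquad L(A,\omega)=\lim_{n\to\infty}\frac1n\int_{\T^d}\ln\norm{A_n(x)}dx.
\]
The cocycle is {\it uniformly hyperbolic} if $\norm{A_n(x)}\geq ce^{cn}$ for some $c>0,$ all $x$ and all $n\geq1.$ In $SL(2,\C)$ this is the same as having a dominated splitting. It is an open condition on $(A,\omega),$ and where it holds $L$ is a pluriharmonic function of $A$ (see \cite{AvilaDensity, AJS}).

The main examples are the Schr\"odinger cocycles
\[
S_{E,v}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},
\]
which are associated with the operators
\begin{equation}\label{eq:Op}
(H_{v,x}\psi)(n)=\psi(n-1)+\psi(n+1)+v(x+n\omega)\psi(n).
\end{equation}
We allow both $E$ and $v$ to be complex.

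We write $C_\rho(\T^d,\cdot)$ for the maps that extend holomorphically to $|\Im z_j|<\rho$ and continuously to the closed strip, with the supremum norm $\norm{\cdot}_\rho.$ On this space $L$ is jointly continuous in $(A,\omega)$ at every rationally independent $\omega.$ This is due to Bourgain and Jitomirskaya \cite{BJ} for $d=1$ and to Bourgain \cite{Bourgain} for $d>1,$ and Powell \cite{Powell} extended it to $M(2,\C)$ cocycles with $\det A\not\equiv0.$

For one frequency there is a structure theorem behind the continuity. If $L(A,\omega)>0,$ then $A(\cdot+iy)$ is uniformly hyperbolic for all small $y\neq0$ \cite{AvilaGlobal}. Avila, Jitomirskaya and Sadel \cite{AJS} showed, in any rank, that the Oseledets filtration is trivial or dominated on an open and dense set. For several frequencies no theorem of this kind has been available, and there is a good reason to doubt one. At large coupling, hyperbolicity of $S_{E,v}$ breaks down near the zeros of $E-v,$ and zeros of a complex function on $\T^2$ survive small perturbations; see the discussion in \cite{DKSingular}.

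We show that the structure theorem nevertheless holds for two frequencies. Call $\omega$ {\it Diophantine} if $\norm{k\cdot\omega}\geq c|k|^{-C}$ for some $c,C>0$ and all $k\in\Z^d\setminus\{0\}.$

\begin{mythm}\label{Thm:Main}
Let $\omega\in\T^2$ be Diophantine and let $\rho>0.$
\begin{enumerate}
\item[(a)] Every $A\in C_\rho(\T^2,SL(2,\C))$ with $L(A,\omega)>0$ is a limit, in $\norm{\cdot}_\rho,$ of uniformly hyperbolic cocycles.
\item[(b)] Let $E\in\C.$ Every $v\in C_\rho(\T^2,\C)$ with $L(S_{E,v},\omega)>0$ is a limit, in $\norm{\cdot}_\rho,$ of potentials $v'$ for which $S_{E,v'}$ is uniformly hyperbolic.
\end{enumerate}
\end{mythm}

\begin{Remark}
Part (a) is optimal in the number of frequencies. Duarte and Klein \cite{DKObstructions} found homotopy classes of multifrequency cocycles that contain no dominated cocycle. In $SL(2,\C)$ such an obstruction can be seen as follows. A uniformly hyperbolic cocycle over $\T^3$ is homotopic to a map into $SU(2)$ that fixes a continuous line field. This map factors through the degree two map $\mathbb P^1\times S^1\to SU(2),$ so its degree is even. If $U:\T^3\to SU(2)$ is analytic of degree one, then no cocycle near $\operatorname{diag}(\lambda,\lambda^{-1})U$ is uniformly hyperbolic. For almost every $\omega$ its exponent is $\ln\lambda+O(1)$ as $\lambda\to\infty,$ by the continuity theorem of \cite{DKSingular}. The same example works on every larger torus.
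\end{Remark}

\begin{Remark}
The closest earlier results are the following.
\begin{enumerate}
\item For $d=1,$ Theorem \ref{Thm:Main} holds for all irrational frequencies \cite{AvilaGlobal, AJS}.
\item For real Schr\"odinger cocycles and any $d,$ uniform hyperbolicity is dense in the $C^0$ topology \cite{ABD}.
\item For real analytic potentials and $d=1,$ gaps are dense in the region $L>0$ for almost every frequency \cite{GSGaps}. For $d\geq2,$ there is instead a large class of real analytic potentials whose spectrum at large coupling is an interval \cite{GSV}.
\end{enumerate}
To our knowledge, Theorem \ref{Thm:Main} is the first density theorem of this kind for analytic cocycles with more than one frequency.
\end{Remark}

The theorem gives a two-frequency form of the generic picture of \cite{AvilaGlobal, AJS}, with a quantized acceleration. Put $\omega^\perp=(-\omega_2,\omega_1).$

\begin{mycor}\label{Cor:Generic}
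Let $\omega\in\T^2$ be Diophantine. There is an open and dense subset of $C_\rho(\T^2,SL(2,\C))$ on which $L$ is pluriharmonic and every cocycle is either uniformly hyperbolic or has zero exponent. For $A$ in this set, $y\mapsto L(A(\cdot+iy),\omega)$ is affine near $0,$ with gradient in $2\pi(\Z^2+\Z\omega^\perp).$
\end{mycor}

Joint continuity of $L$ carries the result to many Liouville frequencies.

\begin{mycor}\label{Cor:Liouville}
The conclusions of Theorem \ref{Thm:Main} hold for a residual set of $\omega\in\T^2.$
\end{mycor}

For the operators \eqref{eq:Op} we obtain a complex counterpart of Cantor spectrum.

\begin{mycor}\label{Cor:Spectrum}
Let $\omega\in\T^2$ be Diophantine. For a residual set of $v\in C_\rho(\T^2,\C)$ and every $x,$ the set $\{E\in\operatorname{spec}H_{v,x}:L(S_{E,v},\omega)>0\}$ is nowhere dense in $\C.$
\end{mycor}

For example, the range of $v_0=\lambda(\cos2\pi x_1+i\cos2\pi x_2)$ is a solid square. If $\lambda>2,$ Herman's bound \cite{Herman} and continuity give $L>0$ at all energies for all $v$ near $v_0.$ For a generic such $v,$ the whole spectrum is therefore nowhere dense.

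We do not treat every rationally independent frequency, or matrices of larger size. We also do not decide whether $\{L=0\}$ has interior points.

Section \ref{Section:Outline} outlines the proof. Section \ref{Section:PSH} confines the failure of hyperbolicity to a bounded number of small discs, and Section \ref{Section:AP} collects facts about products of matrices. Section \ref{Section:Vortices} reduces the discs to finitely many points, and Section \ref{Section:Charge} shows that these points come in pairs of opposite sign. The pairs are cancelled in Section \ref{Section:Cancel}. The results stated above are deduced in Section \ref{Section:Proof}.

\section{A brief description of the argument}\label{Section:Outline}

Put $Y=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right).$ For $y\in\R^2$ and a scalar function $w,$ write
\[
A^y=A(\cdot+iy),\qquad A[w]=A\,(I+wY).
\]
Then $A[w][w']=A[w+w']$ and $S_{E,v}[w]=S_{E,v+w}.$ Both parts of Theorem \ref{Thm:Main} will follow from one statement.

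\begin{mythm}\label{Thm:MainStep}
Let $\omega\in\T^2$ be Diophantine and let $A\in C_{\rho'}(\T^2,SL(2,\C))$ with $\rho'>\rho.$ Suppose that $L=L(A,\omega)>0$ and that the upper right entries of $A$ and $A_2$ do not vanish identically. For every $\epsilon>0$ there are $y\in\R^2$ and a trigonometric polynomial $w,$ with $|y|<\epsilon$ and $\norm w_\rho<\epsilon,$ such that $A^y[w]$ is uniformly hyperbolic.
\end{mythm}

The first step is to choose $y.$ A phase at which $\ln\norm{A_n}$ is abnormally small forces Riesz mass of order $r^2$ in a ball of radius $r$ in $\C^2.$ The $r$-neighborhood of a typical torus $\T^2+iy$ carries mass only $O(nr^2).$ So, up to short pieces of orbit, boundedly many discs contain all the bad phases. The two powers of $r$ agree only for two frequencies.

Next, a small perturbation makes the approximate stable and unstable directions coincide only at finitely many points of these discs, and makes each coincidence nondegenerate. We call these points {\it vortices}. Near a vortex, the complex angle between the two directions is a local diffeomorphism $\R^2\to\C,$ so the vortex has a sign. We show that the vortices can be moved independently and that their signs add up to zero.

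A single vortex cannot be removed by a small perturbation. We therefore place a negative vortex on the forward orbit of each positive one. For an orbit that passes the pair at displacement $\zeta\in\R^2,$ the angle is essentially
\[
P^+(\zeta)P^-(\zeta)+h\mu^{-2}.
\]
Here $P^\pm:\R^2\to\C$ are real-linear maps of opposite orientations, $h\neq0,$ and $\mu$ is the complex expansion factor between the two passages. The product $P^+P^-$ takes its values in a half-plane. If $h\mu^{-2}$ points into the same half-plane, the angle has no zeros. The last step is to rotate $\mu$ into this position while keeping all the vortices fixed.

Several ingredients have a history. Complexifying the phase goes back to Herman \cite{Herman}. Following the tangencies of finite-time stable and unstable directions is the method of Young \cite{Young}. For one frequency and real potentials, resonances between two tangencies produce the spectral gaps in the work of Sinai \cite{Sinai}, Goldstein and Schlag \cite{GSGaps}, and Wang and Zhang \cite{WangZhang}.

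\begin{Remark}
Until the end of Section \ref{Section:Cancel}, $A,$ $\omega$ and a small $\epsilon$ are fixed as in Theorem \ref{Thm:MainStep}. There is one large parameter, an integer $\ell.$ The constants $C$ and $c$ may change from line to line and never depend on $\ell,$ and $o(1)$ refers to $\ell\to\infty.$ Distances are Euclidean.
\end{Remark}

\section{Plurisubharmonic functions and the critical set}\label{Section:PSH}

We use two standard consequences of the Diophantine condition. There is an integer $\tau$ such that
\begin{equation}\label{eq:Sep}
\norm{n\omega}\geq c|n|^{-\tau}\qquad(n\neq0),
\end{equation}
and, for small $\delta,$
\begin{equation}\label{eq:Dense}
\text{any $\lceil\delta^{-\tau}\rceil$ consecutive points of an orbit are $\delta$-dense in $\T^2.$}
\end{equation}

Let $0<\kappa<L$ be a constant depending only on $A$ and $\omega.$ It will be chosen in Lemma \ref{Lem:Good}.

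\begin{mylemma}\label{Lem:LDT}
If $\epsilon$ is small, there is $b\in(0,1)$ such that for all $|y|\leq3\epsilon,$
\begin{gather}
\ln\norm{A_n(x+iy)}\leq n(L+\kappa/10)+C\qquad(x\in\T^2,\ n\geq0),\label{eq:Upper}\\
\left|\{x\in\T^2:\ln\norm{A_n(x+iy)}<n(L-\kappa/10)\}\right|\leq e^{-n^b}\qquad(n\geq C).\label{eq:LDT}
\end{gather}
\end{mylemma}

Both estimates are known. The first is the uniform subadditive ergodic theorem \cite{Furman}, which passes to nearby cocycles by submultiplicativity. The second combines continuity of $L$ with the large deviation theorem in its locally uniform form \cite{GSHolder, DKBook, Powell}.

Define the bad sets
\[
\cB_n(y)=\{x\in\T^2:\ln\norm{A_n(x+iy)}<n(L-\kappa)\},
\]
and put $r=e^{-\ell^b/10}.$

\begin{mylemma}\label{Lem:Few}
For all large $\ell$ there are $|y|<\epsilon$ and at most $C$ points $c_i\in\T^2$ such that every point of $\cB_\ell(y)$ is within $2r$ of some $c_i+n\omega$ with $|n|\leq\ell.$
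\end{mylemma}

\begin{proof}
The function $U(z)=\ln\norm{A_{2\ell}(z)}$ is plurisubharmonic, and $0\leq U\leq C\ell$ for $|\Im z|\leq3\epsilon.$ Testing against a cutoff function shows that the measure $\Delta U$ gives mass at most $C\ell$ to $\{|\Im z|\leq2\epsilon\}.$ By Fubini's theorem there is $|y|<\epsilon$ with
\begin{equation}\label{eq:Slab}
\Delta U(\{|\Im z-y|<r\})\leq C\ell r^2.
\end{equation}

Suppose that $x+n\omega\in\cB_\ell(y)$ for some $0\leq n\leq\ell.$ Let $m(t)$ be the mean of $U$ over the sphere of radius $t$ about $x+iy$ in $\C^2.$ Split $A_{2\ell}$ at the times $n$ and $n+\ell,$ and apply \eqref{eq:Upper} to the outer factors. On a ball of radius $r'=e^{-C\ell}$ the middle factor changes by at most $1.$ Hence
\[
m(r')\leq2\ell L-0.8\kappa\ell.
\]
By \eqref{eq:LDT}, $U\geq2\ell(L-\kappa/10)$ on all but a fraction $Cr^{-2}e^{-\ell^b}$ of the ball of radius $r.$ The spherical mean dominates the solid mean, so
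\[
m(r)\geq2\ell L-0.3\kappa\ell.
\]
Since $m$ is a convex function of $\ln t,$ its left derivative satisfies
\[
rm'(r)\geq\frac{m(r)-m(r')}{\ln(r/r')}\geq c.
\]
Thus the ball of radius $r$ about $x+iy$ has mass $2\pi^2r^3m'(r)\geq cr^2.$

Take a maximal family of points $c_i\in\cB_\ell(y)$ with $\norm{c_i-c_j-n\omega}>2r$ for $i\neq j$ and $|n|\leq\ell.$ By \eqref{eq:Sep}, the balls of radius $r$ about the points $c_i-n\omega+iy,$ $0\leq n\leq\ell,$ are disjoint. Now \eqref{eq:Slab} bounds the size of the family by $C.$
\end{proof}

We fix this $y$ and write $\cB_n=\cB_n(y).$ Given an integer $N,$ define the scales
\[
K_0=N,\qquad K_{i+1}=\left\lceil\exp\left((\ln K_i)^{3/b}\right)\right\rceil,\qquad\delta_i=e^{-K_i}.
\]
We will have $\ell\leq N\leq\exp((\ln\ell)^C).$ All comparisons of scales below follow from two rules: for every fixed $C,$
\begin{equation}\label{eq:Scales}
K_i^C=o(K_{i+1}),\qquad K_{10}^C=o(1/r)=o(e^N).
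\end{equation}
If $\cD$ is a union of discs, $t\cD$ denotes the union of the concentric discs with $t$ times the radius.

\begin{mylemma}\label{Lem:Critical}
There are an integer $N$ with $\ell\leq N\leq\exp((\ln\ell)^C),$ and a union $\cD$ of at most $C$ closed discs of a common radius $r_0\in[r,Cr],$ such that
\begin{enumerate}
\item[(a)] $\cB_\ell\subset\bigcup_{|n|\leq N}(\cD+n\omega);$
\item[(b)] $3\cD\cap(3\cD+n\omega)=\emptyset$ for $0<|n|\leq10K_{10}.$
\end{enumerate}
\end{mylemma}

\begin{proof}
Start with $N=\ell$ and the discs of radius $r_0=2r$ about the $c_i,$ so that (a) holds. If (b) fails, then $\norm{c_i-c_j-n\omega}\leq6r_0$ for some $0<|n|\leq10K_{10}.$ By \eqref{eq:Sep} and \eqref{eq:Scales}, $i\neq j.$ Delete $c_i,$ replace $r_0$ by $7r_0,$ and replace $N$ by $N+10K_{10}.$ This preserves (a). The process stops after at most $C$ steps.
\end{proof}

From now on $N,$ $\cD$ and the scales are fixed. We will localize perturbations with the trigonometric polynomials
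\[
\chi_m(x)=(\cos\pi x_1\cos\pi x_2)^{2m}.
\]
They satisfy $0\leq\chi_m(x)\leq e^{-m\norm x^2},$ and $\chi_m(x)\geq1/2$ for $\norm x\leq c/\sqrt m.$ Also $\norm{\chi_m}_{C^2}\leq Cm^2$ and $\norm{\chi_m}_\rho\leq e^{Cm}.$

\section{Avalanche principle and its consequences}\label{Section:AP}

Let $M_j\in SL(2,\C)$ be a sequence with $\norm{M_j}\leq e^\Gamma,$ where $\Gamma$ is fixed so that this holds for all cocycles near $A.$ For an interval of integers $J=[a,a')$ put $M_J=M_{a'-1}\cdots M_a.$ Write
\[
d(j,k)=d(k,j)=\ln\norm{M_{[j,k)}},\qquad(i|k)_j=d(i,j)+d(j,k)-d(i,k).
\]
We say that $J$ is {\it $(\gamma,K)$-hyperbolic} if
\[
d(i,j)\geq\gamma(j-i)-K\quad\text{and}\quad(i|k)_j\leq K\qquad(a\leq i\leq j\leq k\leq a').
\]
The following form of the Avalanche Principle of \cite{GSHolder} is the local-to-global principle for quasigeodesics; compare \cite{GH, OR}.

\begin{mylemma}\label{Lem:AP}
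There is $C_0=C_0(\gamma,\Gamma)$ with the following property. If $K\geq C_0$ and all subintervals of $J$ of length at most $C_0K$ are $(\gamma,K)$-hyperbolic, then $J$ is $(\gamma/2,C_0K)$-hyperbolic.
\end{mylemma}

\begin{proof}
The numbers $2d(j,k)$ are the distances between the points $M_{[a,j)}^{-1}SU(2)$ of the hyperbolic space $SL(2,\C)/SU(2),$ and $(i|k)_j$ is their Gromov product. So if $K$ exceeds an absolute constant, then for any four indices
\begin{equation}\label{eq:Four}
(i|k)_j\geq\min\{(i|l)_j,(l|k)_j\}-K.
\end{equation}
Let $m=\lceil6K/\gamma\rceil$ and let $t_0<\dots<t_n$ have consecutive differences in $[m,2m).$ Then $d(t_{i-1},t_i)\geq5K$ and $(t_{i-1}|t_{i+1})_{t_i}\leq K.$

We claim that $(t_0|t_{i+1})_{t_i}\leq2K.$ If this holds for $i-1,$ then
\[
(t_0|t_{i-1})_{t_i}=2d(t_{i-1},t_i)-(t_0|t_i)_{t_{i-1}}\geq8K,
\]
and \eqref{eq:Four} gives the claim for $i.$ By symmetry $(t_{i+1}|t_n)_{t_i}\geq8K,$ so \eqref{eq:Four} also gives $(t_0|t_n)_{t_i}\leq3K.$ Moreover,
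\[
d(t_0,t_n)\geq\sum_i\left(d(t_{i-1},t_i)-2K\right)\geq\gamma(t_n-t_0)/2.
\]
Every interval of length at least $m$ has such a subdivision. If one of the intervals involved is shorter, the required bounds follow from $0\leq d(j,k)\leq\Gamma|k-j|.$
\end{proof}

We abbreviate ``$(c,CK)$-hyperbolic'' to {\it $K$-hyperbolic}. The lemmas of this section are applied in succession only a bounded number of times, so these constants remain independent of $\ell.$ Adding at most $CK$ sites to the ends of a $K$-hyperbolic interval leaves it $K$-hyperbolic.

\begin{mylemma}\label{Lem:Good}
Let $\kappa$ be small and $n$ large. If $x+j\omega\notin\cB_n$ for all $j\in J,$ then $J$ is $n$-hyperbolic for $M_j=A^y(x+j\omega).$
\end{mylemma}

\begin{proof}
Let $j\in J$ and $j\leq i\leq k\leq j+n.$ By \eqref{eq:Upper}, $d(i,k)\leq(k-i)L+\kappa n.$ Applying this to $[j,i)$ and $[k,j+n),$ and using $d(j,j+n)\geq n(L-\kappa),$ we get $d(i,k)\geq(k-i)L-3\kappa n.$ So $[j,j+n)$ is $(L,5\kappa n)$-hyperbolic. Choose $\kappa$ with $5\kappa C_0(L,\Gamma)\leq1$ and apply Lemma \ref{Lem:AP}.
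\end{proof}

We need holomorphic substitutes for singular vectors. Let $M\in SL(2,\C)$ have large norm. Its {\it contracted direction} is the line of vectors it shrinks most, and its {\it image direction} is the image of the line it expands most. A {\it frame} for $M$ consists of a standard basis column $e$ and a standard basis row $e^*$ with $\norm{Me},\norm{e^*M}\geq\norm M/3.$ When we first select a frame, we do so with $\sqrt2$ in place of $3.$ It then remains a frame for every matrix of large norm whose two directions are within $1/10$ of those of $M.$ Put
\[
\mu=e^*Me,\qquad u=Me/\mu,\qquad s=e^*M/\mu.
\]
Then $\norm M/10\leq|\mu|\leq\norm M$ and $e^*u=se=1,$ so $1\leq\norm u,\norm s\leq10.$ Since $\det M=1,$
\begin{equation}\label{eq:RankOne}
M=\mu\,us+\mu^{-1}ff^*.
\end{equation}
Here $f$ and $f^*$ depend only on the frame. Up to sign, they are the standard basis column and row with $e^*f=f^*e=0.$ For $M=M_J$ we write $\mu_J,u_J,s_J.$

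\begin{mylemma}\label{Lem:Tools}
Let $J=[a,a')$ be $K$-hyperbolic and let $CK\leq T\leq|J|.$
\begin{enumerate}
\item[(a)] Let $I$ be the initial subinterval of $J$ of length $T.$ The contracted directions of $M_I$ and $M_J$ are $e^{-cT}$-close. If their frames use the same $e,$ then $\norm{s_J-s_I}\leq e^{-cT}.$ The same holds for final subintervals, with image directions, $e^*$ and $u.$
\item[(b)] Replace $M_j$ by $M_j\exp X_j,$ where $X_j\in sl(2,\C)$ and $\max_j\norm{X_j}\leq e^{-CK}.$ Then $J$ remains $K$-hyperbolic and the two directions of $M_J$ move by at most $1/100.$ In particular, $\mu_J,u_J,s_J$ are holomorphic functions of $(X_j).$
\item[(c)] The derivative of $\ln\mu_J$ in the direction $(X_j)$ is $\sum_{j\in J}\tr(X_j\Pi_j),$ where
\[
\Pi_j=\mu_J^{-1}M_{[a,j)}ee^*M_{[j,a')}
\]
is a rank one projection of norm at most $e^{CK}.$ If $[j-T,j+T)\subset J,$ then $\|\Pi_j-\Pi_j^T\|\leq e^{-cT}.$ Here $\Pi_j^T$ is the projection onto the image direction of $M_{[j-T,j)}$ along the contracted direction of $M_{[j,j+T)}.$
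\end{enumerate}
\end{mylemma}

\begin{proof}
(a) If $\phi$ is a unit vector in the contracted direction of $M_I,$ then
\[
\norm{M_J\phi}\leq\norm{M_{J\setminus I}}\norm{M_I}^{-1}\leq e^{CK}\norm{M_I}^{-2}\norm{M_J}\leq e^{-cT}\norm{M_J}.
\]
This compares the directions. The rows $s_I$ and $s_J$ both equal $1$ on $e$ and are $O(e^{-cT})$ on $\phi,$ so they are close. Transposition gives the statement for final subintervals.

(b) Norms of products of length at most $CK$ change by a factor close to $1,$ so Lemma \ref{Lem:AP} applies. By (a), the two directions are determined to within $1/1000$ by such products.

(c) The formula is the product rule, and $\norm{\Pi_j}\leq10\exp((a|a')_j).$ The vectors $\phi_j=M_{[a,j)}e$ satisfy $\norm{\phi_j}\geq|\mu_J|/\|M_{[j,a')}\|\geq e^{-CK}\|M_{[a,j)}\|.$ Hence
\[
\norm{M_{[j-T,j)}\phi_{j-T}}\geq e^{-CK}\norm{M_{[j-T,j)}}\norm{\phi_{j-T}}.
\]
So the range of $\Pi_j$ is $e^{-cT}$-close to that of $\Pi_j^T.$ The same holds for the kernels. The angle between range and kernel is at least $e^{-CK},$ and the claim follows.
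\end{proof}

\begin{mylemma}\label{Lem:Glue}
Let $J_-,J_0,J_+$ be consecutive intervals, where $J_\pm$ are $K$-hyperbolic and $|J_0|\leq CK.$ Suppose that
\[
g=s_{J_+}M_{J_0}u_{J_-}\quad\text{satisfies}\quad|g|\geq e^{-CK}.
\]
If $|J_\pm|\geq C'K$ with $C'$ large enough, then $J_-\cup J_0\cup J_+$ is $K$-hyperbolic.
\end{mylemma}

\begin{proof}
Let $I_\pm\subset J_\pm$ be intervals adjacent to $J_0.$ If both have length at least $C'K,$ then \eqref{eq:RankOne} and Lemma \ref{Lem:Tools}(a) give
\[
M_{I_+}M_{J_0}M_{I_-}=\mu_{I_+}\mu_{I_-}\left(g\,u_{I_+}s_{I_-}+O(e^{CK-cC'K})\right).
\]
This product therefore has norm at least $e^{-CK}\norm{M_{I_+}}\norm{M_{I_-}}.$ If one of $I_\pm$ is shorter, the same bound is trivial, with a larger constant. Both defining inequalities now follow from those for $J_\pm$ and the triangle inequality for $d.$
\end{proof}

The hypothesis on the entries of $A$ enters only through the next lemma.

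\begin{mylemma}\label{Lem:ND}
There is $j_0$ such that, for every cocycle $B$ uniformly close to $A,$ every $x,$ every row $\sigma$ and every column $\phi,$
\[
\max_{0\leq j\leq j_0}\left|\sigma B_j(x)^{-1}YB_j(x)\phi\right|\geq c\norm\sigma\norm\phi.
\]
\end{mylemma}

\begin{proof}
Take $B=A$ and $\sigma,\phi\neq0.$ The $j$th expression vanishes exactly when the line spanned by $A_j(x)^{-1}\binom01$ is $\ker\sigma$ or $\C\phi.$ On a nonempty open set of $x,$ the upper right entries of $A(x),$ $A(x+\omega)$ and $A_2(x)$ are all nonzero. There the lines for $j=0,1,2$ are distinct, so one of the three expressions is nonzero. Every orbit enters this set in bounded time, and compactness finishes the proof.
\end{proof}

\section{Reduction to finitely many vortices}\label{Section:Vortices}

Let $x_0\in2\cD$ and $M_j=A^y(x_0+j\omega).$ By Lemma \ref{Lem:Critical}, $x_0+j\omega\notin\cB_\ell$ for $N<|j|\leq K_{10}.$ So the two {\it flanks} $[-K_{10},-N)$ and $[N,K_{10})$ are $N$-hyperbolic. Select frames for them and set
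\begin{equation}\label{eq:Chart}
g=s_{[N,K_{10})}\,M_{[-N,N)}\,u_{[-K_{10},-N)}.
\end{equation}
We regard $g$ as a function on sequences of matrices near $(M_j),$ in the supremum norm, and call it a {\it chart} centered at $x_0.$ The row $e^*$ of the left flank and the column $e$ of the right flank are its {\it inner vectors}. Let $\partial_jg$ be the derivative in the direction $X_j=Y,$ with all other $X_i=0.$

\begin{mylemma}\label{Lem:Chart}
On a ball of radius $e^{-CN}$ the following hold.
\begin{enumerate}
\item[(a)] The flanks are $N$-hyperbolic. The function $g$ is holomorphic, and its derivatives of order at most two are bounded by $e^{CN}.$
\item[(b)] Let $N^2\leq T\leq K_{10}.$ Define $g^T$ by \eqref{eq:Chart} with $T$ in place of $K_{10}$ and the same inner vectors. Then $|g-g^T|\leq e^{-cT},$ and for all scalars $t_j,$
\begin{equation}\label{eq:Local}
\Big|\sum_jt_j\partial_jg\Big|\leq e^{CN}\max_{|j|\leq T}|t_j|+e^{-cT}\max_j|t_j|.
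\end{equation}
\item[(c)] There is $j\in[0,j_0]$ with $|\partial_jg|\geq e^{-CN}.$
\end{enumerate}
\end{mylemma}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{Lem:Tools}(a),(b) and Cauchy's estimates for $g,$ $g^T$ and $g-g^T.$ For (c), apply Lemma \ref{Lem:ND} at the center with $\sigma=s_{[N,K_{10})}M_{[0,N)}$ and $\phi=M_{[-N,0)}u_{[-K_{10},-N)}.$ Both have norm at least $e^{-CN}.$ Then shrink the ball, using (a).
\end{proof}

Given a cocycle $B$ near $A^y,$ we write $g(x)$ for the value of a chart on the sequence $B(x+j\omega).$ Its differential $D_xg$ is a real-linear map $\R^2\to\C.$ Put $\eta=\delta_1^{1/10}.$ Charts will be evaluated only on sequences within $C\eta$ of their centers, well inside their domains.

\begin{mylemma}\label{Lem:Vortices}
There is a trigonometric polynomial $w_*,$ with $\sup_{\T^2}|w_*|\leq C\eta$ and $\norm{w_*}_\rho=o(1),$ such that $B=A^y[w_*]$ has the following properties. There are points $x_1,\dots,x_R$ within $2\eta$ of $2\cD,$ and charts $g_1,\dots,g_R,$ such that
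\begin{enumerate}
\item[(a)] $g_i(x_i)=0,$ and $P_i=D_xg_i(x_i)$ satisfies $\norm{P_i^{-1}}\leq\delta_1^{-1};$
\item[(b)] the $x_i$ are $\delta_1^2$-separated and $R\leq CK_2^2;$
\item[(c)] if $x\in2\cD$ is at distance at least $2\delta_1^2$ from all the $x_i,$ then $|g(x)|\geq\delta_1^4$ for some chart $g.$
\end{enumerate}
\end{mylemma}

\begin{proof}
We use a quantitative form of Sard's argument. Let $m=N^{4\tau+4}$ and
\[
w_*=\sum_i\sum_{j=0}^{j_0}t_{ij}\,\chi_m(\cdot-c_i-j\omega),\qquad|t_{ij}|\leq\eta,
\]
where the $c_i$ are the centers of the discs of $\cD.$ The two bounds on $w_*$ hold for all such parameters. Cover $2\cD$ by $C\eta^{-2}$ discs of radius $\eta$ with centers in $2\cD,$ and take a chart at each center.

Fix one chart $g,$ and let $x$ range over its doubled disc. By Lemma \ref{Lem:Chart}(c), \eqref{eq:Sep}, and \eqref{eq:Local} with $T=N^2,$ one parameter $t=t_{ij}$ has $|\partial_tg|\geq e^{-CN}.$ By Lemma \ref{Lem:Chart}(a), this derivative is constant up to a factor $1+o(1).$ Freeze the other parameters. Call $(x,t)$ {\it degenerate} if $|g|\leq\delta_1^2$ and the smaller singular value of $D_xg$ is at most $\delta_1.$

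Suppose that $(x,t)$ and $(x',t')$ are degenerate, with $x$ and $x'$ in a square of side $\delta_1.$ Then $|t'-t|\leq e^{CN}\delta_1,$ and Taylor's formula at $(x,t)$ gives
\[
\partial_tg\cdot(t'-t)=-D_xg(x'-x)+O(e^{CN}\delta_1^2).
\]
The right side lies within $e^{CN}\delta_1^2$ of a real line that depends only on $(x,t).$ So each square contributes a set of values of $t$ of area at most $e^{CN}\delta_1^3.$ Summing over squares and charts, the proportion of parameters with a degenerate pair is at most $e^{CN}\delta_1\eta^{-2}=o(1).$ Fix parameters with no degenerate pair.

Let the $x_i$ be a maximal $\delta_1^2$-separated subset of the zeros of the charts in their doubled discs. Then (a) holds. If $x$ lies in one of the covering discs and $|g(x)|<\delta_1^4,$ the inverse function theorem gives a zero of $g$ within $2\delta_1^3$ of $x.$ This proves (c).

It remains to bound $R.$ On the circle $|x-x_i|=\delta_1^2/3,$ the function $g_i$ has modulus at least $c\delta_1^3$ and winding number $\pm1.$ The same is true of $g_i^T$ with $T=K_2.$ Now $g_i^T$ is an entry of $B_{2T}(x-T\omega)$ divided by $\mu_{[-T,-N)}\mu_{[N,T)},$ and this denominator has modulus at least $1$ on the enclosed disc. So one of the four entries has modulus at least $c\delta_1^3$ and nonzero winding number on the circle.

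The entries are bounded by $e^{CT}$ on a fixed complex strip. On $[-1,2]^2$ they are therefore within $e^{-T}$ of polynomials of degree $CT.$ After adding small constants, we may assume that the real zeros of these polynomials are nondegenerate. Each of the $R$ disjoint discs contains such a zero, and B\'ezout's theorem gives $R\leq CT^2.$
\end{proof}

We call the $x_i$ {\it vortices}, and we call the sign of $\det P_i$ the {\it charge} of $x_i.$ The cocycle $B$ is now fixed. We write $g(x;w,\omega')$ for the value of a chart on the sequence $B[w](x+j\omega'),$ and omit $\omega'$ when it equals $\omega.$ We next construct perturbations that act on one vortex at a time.

\begin{mylemma}\label{Lem:Controls}
There are trigonometric polynomials $w_1,\dots,w_R,$ with $\norm{w_i}_{C^2}\leq\delta_3^{-1/100}$ and $\norm{w_i}_\rho\leq\delta_4^{-1},$ such that the matrix
\[
\left(\tfrac d{dt}\big|_{t=0}\,g_l(x_l;tw_i)\right)_{l,i}
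\]
equals the identity up to $O(e^{-cK_3}).$
\end{mylemma}

\begin{proof}
Fix $i.$ Let $j$ be given by Lemma \ref{Lem:Chart}(c) for $g_i,$ and put $z=x_i+j\omega.$ For each $l,$ let $z_l$ be a point of $O_l=\{x_l+n\omega:|n|\leq K_3\}$ nearest to $z,$ so that $z_i=z.$ By \eqref{eq:Sep}, the other points of $O_l$ are at distance at least $cK_3^{-\tau}$ from $z.$ By Lemmas \ref{Lem:Vortices}(b) and \ref{Lem:Critical}(b), $\norm{z_l-z}\geq\delta_1^2$ for $l\neq i.$ Define
\[
w_i(x)=\frac{\chi_m(x-z)}{\partial_jg_i(x_i)}\prod_{l\neq i}\frac{1-\chi_1(x-z_l)}{1-\chi_1(z-z_l)},\qquad m=K_3^{2\tau+2}.
\]
The product is bounded by $(C\delta_1^{-4})^R\leq e^{K_2^4},$ which gives the two norm bounds. The function $w_i$ equals $1/\partial_jg_i(x_i)$ at $z$ and vanishes at the other $z_l.$ It is $O(e^{-cK_3^2})$ at all remaining points of the sets $O_l.$ Apply \eqref{eq:Local} with $T=K_3.$
\end{proof}

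Let $\Xi=\{\xi_1,\dots,\xi_R\},$ where $\norm{\xi_i-x_i}\leq\delta_3.$ We say that $(w,\omega')$ is {\it pinned at $\Xi$} if
\[
\norm w_{C^2}\leq\delta_3^{1/3},\qquad\norm{\omega'-\omega}\leq\delta_3,\qquad|g_i(\xi_i;w,\omega')|\leq\delta_9\quad(1\leq i\leq R).
\]
The first two conditions and Lemma \ref{Lem:Chart}(a) imply that, for $\norm{x-x_i}\leq2\delta_1^2,$
\begin{equation}\label{eq:Deriv}
\norm{D_xg_i(x;w,\omega')-P_i}\leq e^{CN}\norm{x-x_i}+\delta_3^{1/4}\leq\delta_1/2.
\end{equation}

\begin{mylemma}\label{Lem:Pin}
Let $\Xi$ be as above, let $\norm{\omega'-\omega}\leq\delta_3,$ and let $\norm{w_0}_{C^2}\leq K_{10}.$ There is a holomorphic map $p$ from $\{|\theta|<\delta_3\}$ to $\C^R$ such that
\[
w(\theta)=\theta w_0+\sum_ip_i(\theta)w_i
\]
satisfies $g_i(\xi_i;w(\theta),\omega')=0$ for all $i.$ Moreover, $\norm{w(\theta)}_{C^2}\leq\delta_3^{1/3}/2$ and
\begin{equation}\label{eq:pBound}
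\max_i|p_i(\theta)|\leq e^{CN}\left(|\theta|+\max_i\norm{\xi_i-x_i}+\norm{\omega'-\omega}\right).
\end{equation}
\end{mylemma}

\begin{proof}
Consider $G(p)=(g_i(\xi_i;\theta w_0+\sum_lp_lw_l,\omega'))_i$ on the polydisc $\max|p_l|\leq\delta_3^{1/2}.$ By Lemmas \ref{Lem:Controls} and \ref{Lem:Chart}(a), $DG=I+o(1)$ as an operator for the maximum norm. Also, $G(0)$ is bounded by the right side of \eqref{eq:pBound}. So $p\mapsto p-G(p)$ is a contraction of the polydisc. Its fixed point depends holomorphically on $\theta$ and obeys the stated bounds.
\end{proof}

For a pinned cocycle, hyperbolicity can fail only very close to $\Xi.$

\begin{mylemma}\label{Lem:Orbit}
Let $(w,\omega')$ be pinned at $\Xi$ and let $K_2\leq K\leq K_8.$ If $\operatorname{dist}(x+j\omega',\Xi)\geq e^{-K}$ for all $j\in J,$ then $J$ is $K$-hyperbolic for $M_j=B[w](x+j\omega').$
\end{mylemma}

\begin{proof}
By Lemma \ref{Lem:AP} we may assume that $J=[0,n)$ with $n\leq K_{10}/2.$

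Suppose first that $x+j\omega\notin\cD$ for all $j\in J.$ Then $x+j\omega\notin\cB_\ell,$ except possibly within $N$ of the ends of $J.$ By Lemmas \ref{Lem:Good} and \ref{Lem:Tools}(b), $J$ is $N$-hyperbolic.

Otherwise $x'=x+t\omega'\in2\cD$ for some $t\in J.$ If $x'$ is at distance at least $2\delta_1^2$ from the vortices, some chart has $|g(x';w,\omega')|\geq\delta_1^4/2.$ If instead $x'$ is within $2\delta_1^2$ of $x_i,$ then \eqref{eq:Deriv} gives
\[
|g_i(x';w,\omega')|\geq\tfrac12\delta_1e^{-K}-\delta_9\geq e^{-2K}.
\]
In both cases $[t-K_{10},t+K_{10})\supset J$ is $K$-hyperbolic by Lemma \ref{Lem:Glue}.
\end{proof}

If $R=0,$ this lemma shows that $B$ is uniformly hyperbolic. We therefore assume that $R\geq1.$

We adopt the following convention. Let $J$ be a $K_8$-hyperbolic interval. If $J$ begins with the right flank of a passage near a vortex, we use the inner vector $e$ of that vortex's chart in the frame for $M_J.$ If $J$ ends with a left flank, we use the corresponding $e^*.$ Lemma \ref{Lem:Tools}(a) allows this, and shows that
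\begin{equation}\label{eq:Match}
\text{$s_J$ (respectively $u_J$) equals that of the flank up to $O(e^{-cK_{10}}).$}
\end{equation}

\section{The total charge}\label{Section:Charge}

\begin{mylemma}\label{Lem:Charge}
The charges of the vortices add up to zero.
\end{mylemma}

\begin{proof}
We count the zeros of a periodic trace. Let $q\in[\delta_3^{-1},2\delta_3^{-1}]$ be prime, and choose $\omega'\in q^{-1}\Z^2$ within $\delta_3$ of $\omega.$ It has order $q$ in $\T^2.$ Choose the $\xi_i$ one at a time so that the $qR$ points $\xi_i+j\omega'$ are $3\delta_4$-separated. This is possible because $qR\delta_4^2=o(\delta_3^2).$ Apply Lemma \ref{Lem:Pin} with $w_0=0,$ and put
\[
M_j(x)=B[w](x+j\omega'),\qquad F(x)=\tr M_{[-N,q-N)}(x).
\]
The function $F:\T^2\to\C$ is continuous and invariant under translation by $\omega'.$

Remove the discs of radius $\delta_4$ about the points $\xi_i+j\omega'.$ For $x$ in the remaining set, Lemma \ref{Lem:Orbit} shows that the whole periodic sequence is $K_4$-hyperbolic. Its product over a period has spectral radius larger than $1,$ so $F(x)\neq0.$

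Now let $\norm{x-\xi_i}\leq\delta_4.$ The interval $J=[N,q-N)$ is $K_4$-hyperbolic. It begins with the right flank of $g_i$ and, by periodicity, ends with the left flank. By \eqref{eq:RankOne} and \eqref{eq:Match},
\[
F(x)=\tr\left(M_JM_{[-N,N)}\right)=\mu_J(x)\left(g_i(x;w,\omega')+O(e^{-cK_{10}})\right).
\]
The factor $\mu_J$ is continuous and nonzero on the disc. By \eqref{eq:Deriv}, the winding number of $F$ on the boundary circle is therefore the charge of $x_i.$ The same holds on the $q$ translates of this circle. All these circles together bound a surface on which $F\neq0,$ so their winding numbers add up to zero.
\end{proof}

\section{Cancelling the vortices in pairs}\label{Section:Cancel}

We return to the frequency $\omega.$ By Lemma \ref{Lem:Charge} we may relabel the vortices as $x_k^+$ and $x_k^-,$ $1\leq k\leq R/2,$ according to their charges. Their charts and differentials are $g_k^\pm$ and $P_k^\pm.$

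\begin{mylemma}\label{Lem:Sector}
For each $k$ there is $\nu_k\in\C$ with $|\nu_k|=1$ such that
\[
\Re\left(\nu_kP_k^+(\zeta)P_k^-(\zeta)\right)\geq\delta_1^4|\zeta|^2\qquad(\zeta\in\R^2).
\]
\end{mylemma}

\begin{proof}
The map $P_k^-(P_k^+)^{-1}$ of $\C$ reverses orientation. So it has the form $t\mapsto\alpha\bar t+\beta t$ with $|\alpha|>|\beta|.$ The difference $|\alpha|-|\beta|$ is its smaller singular value, which is at least $\delta_1e^{-CN}.$ With $t=P_k^+(\zeta),$ the product equals $\alpha|t|^2+\beta t^2.$ Take $\nu_k=\bar\alpha/|\alpha|$ and use $|t|\geq\delta_1|\zeta|.$
\end{proof}

We now choose where to pin the vortices. By \eqref{eq:Dense} there are integers $n_k$ with
\[
\delta_6^{-3k}\leq n_k\leq2\delta_6^{-3k},\qquad\norm{x_k^++n_k\omega-x_k^-}\leq\delta_5.
\]
Note that $n_k\leq\delta_7^{-1}.$ Choose $\xi_k^+$ within $\delta_5$ of $x_k^+,$ one at a time, so that
\[
\norm{\xi_k^+-\xi_l^+-n\omega}\geq\delta_5^2(1+|n|)^{-2}\qquad(k\neq l,\ n\in\Z).
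\]
At each step this excludes an area of only $CR\delta_5^4.$ Put
\[
\xi_k^-=\xi_k^++n_k\omega,\qquad\Xi=\{\xi_k^\pm\},\qquad Q=\lceil\delta_7^{-2}\rceil.
\]
For $|j|\leq2Q$ and $j\notin\{0,n_k\},$ the point $\xi_k^++j\omega$ is at distance at least $\delta_7^C$ from $\Xi.$ So, for every $w$ pinned at $\Xi,$ Lemma \ref{Lem:Orbit} shows that the intervals
\[
J_k^{\rm in}=[-Q,-N),\qquad J_k=[N,n_k-N),\qquad J_k^{\rm out}=[n_k+N,n_k+Q)
\]
are $K_7$-hyperbolic along the orbit of $\xi_k^+.$ Our convention gives $J_k$ a frame that does not depend on $w.$ Let $\mu_k(w)$ be the resulting value of $\mu_{J_k}.$

\begin{mylemma}\label{Lem:Rotate}
There is a trigonometric polynomial $w_0,$ with $\norm{w_0}_{C^2}\leq K_6$ and $\norm{w_0}_\rho\leq\delta_6^{-1},$ that has the following property. Let $w(\theta)$ be given by Lemma \ref{Lem:Pin}, and let $\Psi_k(\theta)$ be a holomorphic branch of $\ln\mu_k(w(\theta))$ on $|\theta|<\delta_3.$ Then
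\[
|\Psi_k'(0)|\geq n_k/K_6\qquad(1\leq k\leq R/2).
\]
\end{mylemma}

\begin{proof}
We take for $w_0$ a bump placed where the projections $\Pi_j$ are almost constant, so that all visits to the bump contribute with almost the same argument.

{\it Choice of the bump.} Put $\ell_0=\lceil(\ln K_5)^{2/b}\rceil$ and $r_1=e^{-C_1\ell_0},$ where $C_1$ is a large constant. We have $K_5(e^{-\ell_0^b}+Rr_1^2)=o(1).$ So by \eqref{eq:LDT} there is a point whose orbit, for times $|j|\leq2K_5,$ avoids $\cB_{\ell_0}$ and stays more than $2r_1$ from all vortices. This orbit segment is $\ell_0$-hyperbolic for $A^y.$

The projections $\Pi_j$ of this segment are conjugate to each other by the cocycle and have norm at least $1.$ By Lemma \ref{Lem:ND}, there is $j\in[0,j_0]$ for which $\pi_0=\tr(Y\Pi_j)$ satisfies $|\pi_0|\geq c.$ Let $z$ be the point of the orbit at this time.

Let $T=\lfloor K_5/2\rfloor.$ Consider any sequence $B[w](x+j\omega)$ with $\norm{x-z}\leq r_1$ and $w$ pinned. It is within $Cr_1$ of the sequence $A^y(z+j\omega),$ so $[-T,T)$ is $\ell_0$-hyperbolic for it. We claim that
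\begin{equation}\label{eq:PiConst}
\left|\tr(Y\Pi_0^T)-\pi_0\right|\leq|\pi_0|/4.
\end{equation}
Indeed, by Lemma \ref{Lem:Tools}(c) we may replace both projections involved by the corresponding $\Pi_0^{T_0},$ where $T_0=\lceil C\ell_0\rceil,$ with error $o(1).$ The latter is a function of $2T_0$ matrices with Lipschitz constant $e^{C\ell_0}.$ So \eqref{eq:PiConst} holds if $C_1$ is large.

Set $w_0=\chi_m(\cdot-z)$ with $m=\lceil K_5r_1^{-2}\rceil.$ Every fixed power of $m$ is $o(K_6),$ which gives the two norm bounds. Outside the disc of radius $r_1$ about $z$ we have $w_0\leq\delta_5.$ This includes the points $\xi+j\omega$ with $\xi\in\Xi$ and $|j|\leq K_5.$ Differentiate the equations in Lemma \ref{Lem:Pin}, and use \eqref{eq:Local} at the scale $K_5.$ We get $p'(0)=O(e^{-cK_5}),$ and hence
\begin{equation}\label{eq:Tangent}
\sup_{\T^2}|w'(0)-w_0|\leq e^{-cK_5}.
\end{equation}

{\it Removal of the close passages.} Fix $k.$ Consider the times $t\in J_k$ at which $\xi_k^++t\omega$ is within $\delta_4$ of $\Xi.$ By Lemma \ref{Lem:Critical}(b), these times, together with $0$ and $n_k,$ are more than $10K_{10}$ apart. Remove the intervals $[t-N,t+N)$ from $J_k.$ What remains is a family $\mathcal I$ of intervals, and \eqref{eq:Sep} gives
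\[
\#\mathcal I\leq1+R\left(1+Cn_k\delta_4^{1/\tau}\right)\leq n_k\delta_4^c.
\]
For every $|\theta|<\delta_3,$ each $I\in\mathcal I$ is $K_4$-hyperbolic by Lemma \ref{Lem:Orbit}. It begins and ends with flanks, so its frame does not depend on $\theta.$ Thus
\[
\mathcal E(\theta)=\Psi_k(\theta)-\sum_{I\in\mathcal I}\ln\mu_I
\]
is holomorphic on $|\theta|<\delta_3.$ Since $J_k$ is $K_7$-hyperbolic, $|\Re\mathcal E|\leq CK_7\,\#\mathcal I$ there. The gradient estimate for harmonic functions gives
\begin{equation}\label{eq:Error}
|\mathcal E'(0)|\leq CK_7\delta_3^{-1}\#\mathcal I\leq n_k\delta_4^c.
\end{equation}

{\it The main term.} Apply Lemma \ref{Lem:Tools}(c) to each $I\in\mathcal I.$ Its projections have norm at most $e^{CK_4}.$ Let $V$ be the set of $j\in J_k$ with $\norm{\xi_k^++j\omega-z}\leq r_1.$ By the choice of $z,$ each interval $[j-T,j+T)$ with $j\in V$ lies in a single $I\in\mathcal I.$ Combining \eqref{eq:PiConst}, \eqref{eq:Tangent} and \eqref{eq:Error}, we obtain
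\[
\Psi_k'(0)=\sum_{j\in V}w_0(\xi_k^++j\omega)\,\pi_j+O(n_k\delta_4^c),\qquad|\pi_j-\pi_0|\leq|\pi_0|/2.
\]
The weights are nonnegative. By \eqref{eq:Dense}, at least $cn_km^{-\tau/2}$ of them are at least $1/2.$ Therefore $|\Psi_k'(0)|\geq cn_km^{-\tau/2}-Cn_k\delta_4^c\geq n_k/K_6.$
\end{proof}

Because the $n_k$ are lacunary, one parameter controls all the arguments at once.

\begin{mylemma}\label{Lem:Phases}
For any numbers $\alpha_k\in\C\setminus\{0\}$ there is $|\theta|\leq\delta_6^2$ such that
\[
\left|\arg\left(\alpha_k\,\mu_k(w(\theta))^{-2}\right)\right|\leq\pi/6\qquad(1\leq k\leq R/2).
\]
\end{mylemma}

\begin{proof}
We have $|\Re\Psi_k|\leq Cn_k$ on $|\theta|<\delta_3.$ Hence $|\Psi_k'|\leq Cn_k\delta_3^{-1}$ and $|\Psi_k''|\leq Cn_k\delta_3^{-2}$ on $|\theta|\leq\delta_3/2.$ Choose $\varphi$ so that $|\Im(e^{i\varphi}\Psi_k'(0))|\geq|\Psi_k'(0)|/(10R)$ for all $k.$ On the interval $0\leq t\leq\delta_6^2,$ the function $\Im\Psi_k(te^{i\varphi})$ is then monotone, with speed between $n_k\delta_3$ and $Cn_k\delta_3^{-1}.$

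So every subinterval of length $4\pi/(n_k\delta_3)$ contains an interval of length $c\delta_3/n_k$ on which the $k$th condition holds. We have $\delta_6^2\geq4\pi/(n_1\delta_3)$ and $c\delta_3/n_k\geq4\pi/(n_{k+1}\delta_3).$ These intervals can therefore be chosen nested.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:MainStep}]
Fix $k,$ and consider sequences near $M_j=B[w](\xi_k^++j\omega),$ where $w$ is pinned at $\Xi.$ Write
\[
u=u_{J_k^{\rm in}},\qquad s=s_{J_k^{\rm out}},\qquad M^+=M_{[-N,N)},\qquad M^-=M_{[n_k-N,n_k+N)}.
\]
Applying \eqref{eq:RankOne} to $M_{J_k}$ gives the exact identity
\begin{equation}\label{eq:Double}
sM^-M_{J_k}M^+u=\mu_{J_k}\left(\lambda_k^+\lambda_k^-+h_k\,\mu_{J_k}^{-2}\right),
\end{equation}
where
\[
\lambda_k^+=s_{J_k}M^+u,\qquad\lambda_k^-=sM^-u_{J_k},\qquad h_k=(sM^-f)(f^*M^+u).
\]
By \eqref{eq:Match},
\begin{equation}\label{eq:Lambda}
\lambda_k^\pm=g_k^\pm+O(e^{-cK_{10}}).
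\end{equation}

Let $h_k^0$ be the value of $h_k$ computed with the chart flanks in place of $J_k^{\rm in}$ and $J_k^{\rm out},$ for the cocycle $B$ at the vortices $x_k^\pm.$ At $x_k^+,$ the vector $M^+u$ has norm at least $e^{-CN}.$ It is annihilated by a row of norm at most $10$ that equals $1$ on $e,$ because $g_k^+(x_k^+)=0.$ Hence $|f^*M^+u|\geq e^{-CN}.$ The other factor is treated in the same way. By \eqref{eq:Match} and Cauchy's estimates on the chart domains,
\begin{equation}\label{eq:h}
|h_k^0|\geq e^{-CN},\qquad h_k=h_k^0+O(\delta_3^{1/4})=(1+o(1))h_k^0.
\end{equation}

{\it Choice of the perturbation.} Apply Lemma \ref{Lem:Phases} with $\alpha_k=\nu_kh_k^0,$ and fix the resulting $\theta.$ For the cocycle $B[w(\theta)],$ select the frame vectors at the far ends of $J_k^{\rm in}$ and $J_k^{\rm out}.$ By Lemma \ref{Lem:Tools}(b), all terms of \eqref{eq:Double} are holomorphic on a ball of sequences of radius $e^{-CK_7},$ and \eqref{eq:Lambda} and \eqref{eq:h} hold on that ball. By Cauchy's estimates, \eqref{eq:Lambda} also holds for first derivatives on a ball of half the radius.

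Consider the numbers $\lambda_k^\pm$ along the orbits of the $\xi_k^+,$ as functions of $p$ near $p(\theta).$ Their Jacobian is $I+o(1),$ as in Lemma \ref{Lem:Pin}, and they are $O(e^{-cK_{10}})$ at $p(\theta).$ So we can change $p$ by $O(e^{-cK_{10}})$ to make all of them vanish exactly. Call the resulting perturbation $w.$ It is still pinned at $\Xi,$ and \eqref{eq:pBound} gives
\[
\norm w_\rho\leq\delta_6^2\delta_6^{-1}+Re^{CN}\delta_5\delta_4^{-1}=o(1).
\]

{\it Orbits that pass through a pair.} Let $M_j=B[w](\xi_k^++\zeta+j\omega)$ with $|\zeta|\leq\delta_8.$ The functions $\lambda_k^\pm$ vanish at $\zeta=0.$ By \eqref{eq:Deriv} and the derivative form of \eqref{eq:Lambda},
\[
\lambda_k^\pm=P_k^\pm(\zeta)+O(\delta_2|\zeta|).
\]
Lemma \ref{Lem:Sector} now gives $\Re(\nu_k\lambda_k^+\lambda_k^-)\geq0.$

By Lemma \ref{Lem:Tools}(c), $\ln\mu_{J_k}$ differs from $\Psi_k(\theta)$ by at most $n_ke^{CK_7}\delta_8=o(1).$ So \eqref{eq:h} and the choice of $\theta$ give
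\[
\Re\left(\nu_kh_k\mu_{J_k}^{-2}\right)\geq\tfrac12|h_k^0|\,|\mu_{J_k}|^{-2}.
\]
The two terms in \eqref{eq:Double} therefore cannot cancel, and
\[
\left|sM_{[-N,n_k+N)}u\right|\geq\frac{|h_k^0|}{2|\mu_{J_k}|}\geq e^{-Cn_k}.
\]
By Lemma \ref{Lem:Glue} with $K=\delta_7^{-1},$ the interval $[-Q,n_k+Q)$ is $\delta_7^{-1}$-hyperbolic.

{\it All orbits.} Let $x\in\T^2$ be arbitrary, and let $I$ be an interval of length at most $Q.$ Suppose that the orbit of $x$ comes within $\delta_8$ of $\xi_k^+$ or $\xi_k^-$ at a time in $I.$ Since $\xi_k^-=\xi_k^++n_k\omega,$ the interval $I$ then lies in an orbit segment of the kind just treated. Otherwise $I$ is $K_8$-hyperbolic by Lemma \ref{Lem:Orbit}. In both cases $I$ is $\delta_7^{-1}$-hyperbolic. As $Q\geq\delta_7^{-2},$ Lemma \ref{Lem:AP} yields
\[
\ln\norm{B[w]_n(x)}\geq cn-C\delta_7^{-1}\qquad(x\in\T^2,\ n\geq1).
\]
Thus $B[w]=A^y[w_*+w]$ is uniformly hyperbolic, and $\norm{w_*+w}_\rho<\epsilon$ once $\ell$ is large.
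\end{proof}

\section{Proof of density}\label{Section:Proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By continuity of $L,$ positivity of the exponent survives the small preliminary perturbations below.

(a) Approximate $A$ in $\norm\cdot_\rho$ by a trigonometric polynomial, and divide by the square root of its determinant. This reduces us to the case where $A$ extends to a wider strip.

Multiplying on the right by $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right),$ for a suitable small $t,$ we may assume that the upper right entry $a$ of $A$ is not identically zero. Replacing $A$ by $A[t],$ with $t$ constant, keeps $a$ and adds $t\,a(x+\omega)a(x)$ to the upper right entry of $A_2.$ So the hypotheses of Theorem \ref{Thm:MainStep} can be arranged. The cocycles $A^y[w]$ that it provides tend to $A$ in $\norm\cdot_\rho$ as $\epsilon\to0.$

(b) We may assume that $v$ is a trigonometric polynomial and that $v\not\equiv E.$ The two upper right entries are $-1$ and $v(x+\omega)-E.$ Theorem \ref{Thm:MainStep} applies, and $S_{E,v}^y[w]=S_{E,v'}$ with $v'=v(\cdot+iy)+w.$
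\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Generic}]
Take the union of the uniformly hyperbolic cocycles and the interior of $\{L=0\}.$ It is open, $L$ is pluriharmonic on it, and it is dense by Theorem \ref{Thm:Main}.

Let $A$ be an interior point of $\{L=0\}.$ We may discard the boundary of the set of uniformly hyperbolic cocycles, and also the boundary of the open set
\[
\mathcal Z=\bigcup_{m}\operatorname{int}\mathcal Z_m,\qquad\mathcal Z_m=\{A:L(A^y,\omega)=0\text{ for all }|y|\leq\rho/m\},\quad m\geq2.
\]
So for the zero exponent case it suffices to show that $\mathcal Z$ is dense in the interior of $\{L=0\}.$ We may thus assume that $A$ extends to a wider strip.

Let $W\in C_\rho(\T^2,sl(2,\C))$ be small. For $y\in\R^2$ and $n\geq1,$ compare $A^ye^{W^y}$ with nearby cocycles in $C_\rho$ as follows. The function
\[
\Lambda(y,W)=L(A^ye^{W},\omega)
\]
vanishes when $|y|$ and $\norm W_\rho$ are small. If $W$ also extends to a wider strip, then $\norm{W^y}_\rho$ is small for small $y,$ so $Ae^W\in\bigcup_m\mathcal Z_m.$ This proves that $y\mapsto L(A^y,\omega)$ vanishes near $0$ for a dense set of interior points of $\{L=0\},$ namely those that extend to a wider strip. It does not by itself give an open set of such points. Accordingly, in the zero exponent case, the last sentence of Corollary \ref{Cor:Generic} is asserted only for cocycles that extend to a wider strip.

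Now let $A$ be uniformly hyperbolic. Its unstable line bundle has, on $\R^2,$ a smooth nonvanishing section with
\[
u(x_1+1,x_2)=u(x),\qquad u(x_1,x_2+1)=e^{2\pi inx_1}u(x)
\]
for some $n\in\Z.$ Let $s(x)$ be the row that annihilates the stable direction and has $su=1.$ Write $A(x)u(x)=\lambda(x)u(x+\omega).$ Then $\lambda$ is periodic in $x_1,$ and $\lambda(x_1,x_2+1)=e^{-2\pi in\omega_1}\lambda(x).$ With $a_k=s\,\partial_ku,$ differentiation gives
\[
sA^{-1}(\partial_kA)u=\partial_k\ln\lambda+a_k(x+\omega)-a_k(x).
\]
The functions $a_1-2\pi inx_2$ and $a_2$ are periodic. So the integrals of the left side over $[0,1]^2,$ for $k=1,2,$ form a vector in $2\pi i(\Z^2-n\omega^\perp).$ By Lemma \ref{Lem:Tools}(c), $\nabla_yL$ is minus the imaginary part of this vector. The same argument applies at all small $y.$ The gradient is therefore a continuous function with values in a countable set, and so it is constant near $0.$
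\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Liouville}]
Let $(\mathcal U_j)$ be a countable basis of open sets in $C_\rho(\T^2,SL(2,\C)).$ Let $O_j$ be the open set of frequencies for which $\mathcal U_j$ contains a uniformly hyperbolic cocycle. The rationally independent $\omega$ outside $\bigcup_j\partial O_j$ form a residual set.

Take such an $\omega,$ and let $A\in\mathcal U_j$ have $L(A,\omega)>0.$ By joint continuity \cite{Bourgain, Powell}, $L(A,\omega')>0$ for all $\omega'$ near $\omega.$ By Theorem \ref{Thm:Main}, the Diophantine ones among these lie in $O_j.$ So $\omega\in\overline{O_j},$ and hence $\omega\in O_j.$ For part (b), apply the same argument to $E-v.$
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Spectrum}]
For $E\in\Q+i\Q,$ let $\mathcal V_E$ be the open set of $v$ for which $S_{E,v}$ is uniformly hyperbolic. For such $v$ we have $E\notin\operatorname{spec}H_{v,x},$ because the stable and unstable solutions give an exponentially decaying Green's function.

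Let $v$ lie outside the meager set $\bigcup_E\partial\mathcal V_E.$ By Theorem \ref{Thm:Main}(b), $v\in\mathcal V_E$ whenever $E\in\Q+i\Q$ and $L(S_{E,v},\omega)>0.$ The resolvent set is therefore open and dense in the open set $\{E:L(S_{E,v},\omega)>0\}.$
\end{proof}

\end{document}
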